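\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
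\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cX}{\mathcal X}
\newcommand{\bC}{\mathbb C}\newcommand{\bH}{\mathbb H}\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\sL}{\mathsf L}\newcommand{\bb}{\mathbf b}

\title{Selvage and Braid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be the moduli space of stable vector bundles of any rank $r$ on a curve of genus $g\ge2$, with a fixed determinant of degree prime to $r$. We prove that $D^b(N)$ has a semiorthogonal decomposition, with no phantom, into derived categories of products of symmetric powers of the curve and copies of its Jacobian. The proof rests on a Hartogs-type extension theorem for stability conditions. It shows that decompositions governed by quantum cohomology descend along blow-ups and projective bundles.
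\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\ge2$ with Jacobian $J$. Fix $r\ge2$ and a line bundle $\Lambda$ of degree prime to $r$. The stable bundles of rank $r$ and determinant $\Lambda$ form a Fano manifold $N$ of Picard number one.

\begin{theorem}\label{Main}
$D^b(N)$ has a semiorthogonal decomposition all of whose blocks have the form
\[
D^b\bigl(\Sym^{k_1}C\times\dots\times\Sym^{k_m}C\times J^{r-1-m}\bigr),\qquad 0\le k_i\le g-1 .
\]
The blocks are counted by the unique polynomial that expresses $H^*(N)$ in terms of $H^*(\Sym^kC)$, $1\le k\le g-1$, and $H^*(J)$ in the representation ring of $\mathrm{Sp}_{2g}$.
\end{theorem}

For $r=2$ this is the conjecture of Narasimhan and Belmans--Galkin--Mukhopadhyay \cite{BGM}. Its blocks were constructed in \cite{TT,XY}, and Tevelev \cite{Te} proved that they generate. In higher rank, decompositions of this kind were predicted by G\'omez--Lee \cite{GL} and Xu--Yau \cite{XY}. Lee--Moon \cite{LM} embedded single symmetric powers. Xu \cite{Xu} embedded a semiorthogonal collection of their products and left its complement undetermined.

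The obstacle is cancellation. As in \cite{Te}, wall-crossing for stable pairs decomposes a variety lying over $N$, and this decomposition has to be mutated into one that contains $D^b(N)$. Tevelev writes the braid down. We do not, and so we obtain no formulas for the kernels. Instead we prove that a suitable braid exists for a general reason.

\begin{theorem}\label{General}
There is a class $\cR$ of smooth projective varieties, each with a semiorthogonal decomposition determined up to mutation by its quantum cohomology, which has the following properties. Write $\bb(X)$ for the formal sum of the equivalence classes of the blocks.
\begin{enumerate}
\item[(a)] If $K_X$ is semiample and the quantum cohomology of $X$ converges (for example, if $K_X$ is ample), then $X\in\cR$ and $\bb(X)=[D^b(X)]$.
\item[(b)] If $V$ is a vector bundle on $X$, then $X\in\cR$ if and only if $\bP(V)\in\cR$. In this case $\bb(\bP(V))=\rk V\cdot\bb(X)$.
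\item[(c)] If $S\in\cR$ has codimension $c$ in $X$, then $X\in\cR$ if and only if $\Bl_SX\in\cR$. In this case $\bb(\Bl_SX)=\bb(X)+(c-1)\bb(S)$.
\end{enumerate}
\end{theorem}

Kontsevich conjectured that such decompositions exist for all varieties. See \cite{SS,KKPY} for the cohomological side and \cite{ESS} for surfaces. Following Halpern-Leistner \cite{HL}, we obtain them from stability conditions whose central charges solve the quantum differential equation.

The idea is as follows. On a blow-up $Y$ we construct these stability conditions over a tube that starts deep in the complexified ample cone, crosses the wall of the contraction, and goes to infinity in the direction of $K_Y$. The base of this tube is not convex. We show that the family extends over its convex hull, which reaches all other contractions of $Y$.

Section~\ref{Selvage} proves the extension theorem. Sections~\ref{Slip}--\ref{Draft} construct the tube for two elementary morphisms, and Section~\ref{Fulling} proves Theorem~\ref{General} for them. Section~\ref{Unpicking} reduces the general case to these. Theorem~\ref{Main} is proved in Section~\ref{Cloth}. The main external inputs are Li's construction of stability conditions \cite{Li} and the formal decomposition theorems of Iritani \cite{I3} and Iritani--Koto \cite{IK}.

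\subsection*{Notation and conventions}
Varieties are smooth, projective and connected over $\bC$. Categories are admissible subcategories of their derived categories, and functors are derived Fourier--Mukai functors. A \emph{functional} is a homomorphism $K_{\rm num}\to\bC$. Stability conditions $\sigma=(Z,\cP)$ have the support property on $K_{\rm num}$, and we call $\sigma$ a \emph{lift} of $Z$. The \emph{factors} of an object $E$ are its Harder--Narasimhan factors. We write $E\ge a$ or $E\in[a,b]$ for bounds on their phases. The mass $m_\sigma$ is subadditive in triangles \cite{Ik}. Put
\[
\|W\|_\sigma=\sup\{|W(E)/Z(E)|: E\text{ semistable}\}.
\]
Distances are taken in Bridgeland's metric, which measures phases and logarithms of masses. If $\|Z'-Z\|_\sigma=\epsilon$ is small, then $Z'$ has a lift at distance $O(\epsilon)$ from $\sigma$ \cite{Br,Bay}. Thus a lifted path has speed $O(\|\dot Z\|_\sigma)$, is determined by one of its points, and continues as long as the norms of a basis of functionals stay bounded. For $c\in\bC^*$ with a chosen argument, $c\sigma$ is the rescaled condition.

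A functor has \emph{amplitude} in $[a,b]$, and \emph{width} at most $b-a$, if it maps $\cP(\phi)$ into $\cP[\phi+a,\phi+b]$ for all $\phi$. A subcategory is \emph{invariant} if it contains the factors of its objects. We call $\sigma$ \emph{tame} if it has a mass--Hom bound \cite{HLR}: $\dim\Hom^*(G,E)\le C_G\,m_\sigma(E)$ for every $G$. Tameness is constant on connected components. Every kernel is built from exterior products by cones and summands. Hence every functor has bounded amplitude, and it increases masses by a bounded factor if its source is tame.

\section{Selvage}\label{Selvage}

A holomorphic family of stability conditions is controlled by its edge. The goal of this section is an analogue of Bochner's tube theorem.

\begin{theorem}\label{Tube}
Let $U\subset\bR^m$ be open and convex. Let $Z,W_1,\dots,W_l$ be holomorphic families of functionals on $U+i\bR^m$, the $W_j$ forming a basis at every point. Suppose they are equivariant: translations by a lattice in $i\bR^m$ act on them through autoequivalences. Given an equivariant lift of $Z$ over $p+i\bR^m$, let $\Omega$ be the set of endpoints of paths from $p$ over whose tubes this lift continues.

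Then $\Omega$ is open and convex, and the continuation is single-valued. For every equivariant holomorphic $W$, the function $x\mapsto\sup_y\log\|W\|_{\sigma_{x+iy}}$ is convex on $\Omega$.
\end{theorem}

\begin{lemma}\label{Subharmonic}
If $\sigma_t$ and $W_t$ depend holomorphically on $t\in\bC$, then $\log\|W_t\|_{\sigma_t}$ is subharmonic.
\end{lemma}

\begin{proof}
The function $f(t)=\|W_t\|_{\sigma_t}$ is continuous. Let $K_t$ be the closure of the set of classes $[E]/|Z_t(E)|$ of $\sigma_t$-semistable objects. It is compact. Choose an extreme point $x$ of the convex hull of $K_0$ with $|W_0(x)|=f(0)$. Dividing $Z_t$ and $W_t$ by $Z_t(x)$, we may assume that $Z_t(x)=1$. By the Blaschke--Privalov criterion, it suffices to prove
\begin{equation}\label{touch}
f(t)\ge|W_t(x)|\bigl(1-o(|t|^2)\bigr).
\end{equation}

Write $x=\lim[E_n]/|Z_0(E_n)|$, where the $E_n$ are $\sigma_0$-semistable with phases tending to $0$. Along a subsequence, their $\sigma_t$-factors define a positive measure $\mu_t$ on $K_t$ with $\int y\,d\mu_t=x$. On its support $Z_t=1+O(|t|)$. Any limit of $\mu_t$ as $t\to0$ is a probability measure on the convex hull of $K_0$ with barycenter $x$. Since $x$ is extreme, $\int|y-x|\,d\mu_t\to0$.

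The part $A_n$ of $E_n$ of positive $\sigma_t$-phase is a subobject of $E_n$ in $\cP_0(-\frac12,\frac12]$. So $\Im Z_0(A_n)/|Z_0(E_n)|$ is nonpositive in the limit. Since $Z_t-Z_0$ vanishes on $x$, we get
\[
\tfrac12\int|\Im Z_t|\,d\mu_t=\int(\Im Z_t)^+d\mu_t\le\int|Z_t-Z_0|\,d\mu_t=o(|t|).
\]
The total mass of $\mu_t$ is therefore $1+\int(1-\Re Z_t)\,d\mu_t\le1+\int(\Im Z_t)^2d\mu_t=1+o(|t|^2)$. This gives \eqref{touch}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tube}]
The tube over a point is compact modulo the lattice. So $\Omega$ is open, and polygonal paths suffice. Over any segment on which the lift exists, the last assertion follows from Lemma~\ref{Subharmonic} and the three-lines theorem.

Suppose the lift exists over two sides $[a,b]$, $[a,c]$ of a triangle. Sweep the triangle by segments parallel to $[b,c]$, starting from $a$. On each of them the norms of the $W_j$ are bounded by their maxima over the two sides. Hence the lift extends over the triangle. It follows that every polygonal path can be straightened without changing the continuation, and that $\Omega$ is convex.
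\end{proof}

\section{Slip Stitch}\label{Slip}

Suppose the blocks of $\cC=\langle\cA_1,\dots,\cA_n\rangle$ carry stability conditions. The \emph{gap} is the infimum of $\phi(B)-\phi(A)$ over semistable $A\in\cA_i$, $B\in\cA_j$ with $i<j$ and $\Hom(A,B)\ne0$. If it exceeds $1$, then $\cP(\phi)=\bigoplus\cP_i(\phi)$ is a stability condition on $\cC$ (cf.\ \cite{CP}): adjacent factors in the wrong order have no extensions and can be interchanged. We call this condition \emph{glued}. Along a path, a glued condition stays glued while the gap stays at least $2$.

In this section the phases of a light block slip past those of a heavy one. The picture comes from the study of massless objects in \cite{BPPW,HLR}.

\begin{notation}
Let $\cC=\langle\cB,\cA\rangle$ or $\langle\cA,\cB\rangle$, with projection $\pr:\cC\to\cA$. Let $p^*,p^!$ be the adjoints of the inclusion of $\cB$. The cone of $p^!\to p^*$ is $T\circ\pr$ for a functor $T:\cA\to\cB$. Given $\sigma_\cA$ and $\sigma_\cB$, put
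\[
\epsilon(\sigma_\cA,\sigma_\cB)=\sup_F\,m(TF)/m(F).
\]
A lift of $Z_\cA\oplus Z_\cB$ is \emph{adapted} if it restricts to $\sigma_\cB$ on $\cB$ and $\pr$ has amplitude in $[-\frac1{10},\frac1{10}]$.
\end{notation}

\begin{proposition}\label{Crossing}
The following holds while $\epsilon(\sigma_\cA,\sigma_\cB)$ is below an absolute constant.
\begin{enumerate}
\item[(a)] An adapted lift $\sigma$ is unique. It satisfies $\|W\|_\sigma\le3\|W\|_{\sigma_\cA}+3\|W\|_{\sigma_\cB}$, and $m_\sigma\le3m_{\sigma_\cA}$ on $\cA$.
\item[(b)] An adapted lift continues along any path of pairs $(\sigma_\cA,\sigma_\cB)$ and stays adapted.
\item[(c)] On the other orthogonal $\cA'\simeq\cA$ of $\cB$, the central charge has a lift $O(\epsilon)$-close to $\sigma_\cA$. If the gap of either decomposition exceeds $1$, the glued condition is the adapted lift.
\end{enumerate}
\end{proposition}

We start with three lemmas.

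\begin{lemma}\label{Unique}
Let $\sigma,\sigma'$ have the same central charge. Consider a class of objects closed under shifts and under truncations for both. Suppose that $\Hom(E,E')=0$ whenever $E,E'$ in this class are semistable, one for $\sigma$ and the other for $\sigma'$, and $\phi(E)>\phi(E')+1$. Then $\sigma$ and $\sigma'$ agree on this class.
\end{lemma}

\begin{proof}
Take $\theta$ which is not a phase for either condition. Let $E\in\cP'(<\theta)$, and let $A\to E\to B$ be its $\sigma$-truncation at $\theta$. Then $B[-1]\in\cP'(<\theta)$, so $A\in\cP'(<\theta)$. Thus $A$ lies in $\cP(\theta,\theta+1)\cap\cP'(\theta-1,\theta)$, and its central charge forces $A=0$. Now use symmetry.
\end{proof}

\begin{lemma}\label{Kernel}
The kernel of a functor $\Phi$ of width less than $1$ is invariant.
\end{lemma}

\begin{proof}
If $\Phi E=0$ and $A\to E\to B$ is a truncation, then $\Phi A\simeq\Phi B[-1]$. These two objects have disjoint ranges of phases.
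\end{proof}

\begin{lemma}\label{Bootstrap}
Let $\Phi$ have amplitude in $[-\frac15,\frac15]$ and let $\epsilon<\frac1{20}$. Suppose that for every semistable $E$ with $\Phi E\ne0$, the phase of $Z(\Phi E)$ is within $\epsilon$ of $\phi(E)$.
\begin{enumerate}
\item[(a)] If $\Phi G\ge\theta+\epsilon$, then $\Phi$ kills the factors of $G$ of phase less than $\theta$. The dual statement also holds.
\item[(b)] If $\Phi\Phi^L$ has amplitude $\ge-\epsilon$, where $\Phi^L$ is the left adjoint, then $\Phi$ has amplitude in $[-2\epsilon,2\epsilon]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $\theta'\in[\theta-\frac15,\theta]$, the truncation triangle gives $\Phi G_{<\theta'}\in[\theta+\epsilon,\theta'+\frac15)$. So $\Phi G_{<\theta-1/5}=0$. Then $Z(\Phi G_{<\theta})$ is a sum of vectors with phases in $[\theta-\frac15-\epsilon,\theta+\epsilon)$, which forces $\Phi G_{<\theta}=0$. Apply Lemma~\ref{Kernel}.

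(b) Let $E,F$ be semistable with $\phi(F)>\phi(E)+2\epsilon$. A map $\Phi^LF\to E$ factors through $(\Phi^LF)_{\le\phi(E)}$, which $\Phi$ kills by (a). Hence $\Hom(F,\Phi E)=0$. The lower bound is dual.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Crossing}]
By duality, assume $\cC=\langle\cB,\cA\rangle$. Then there are triangles $\pr E\to E\to p^*E$. Let $\sigma$ be adapted and $E$ semistable. Rotate so that $\phi(E)=0$. Then $p^!E\le0$ and $B=p^*E\ge0$. The cone of $p^!E\to B$ has mass at most $\mu=\epsilon\,m(\pr E)$.

For $\theta\ge0$, the cohomology objects of $B$ in the hearts $\cP(\theta+k,\theta+k+1]$, $k\ge0$, inject into those of the cone. So the sum of $|\Im e^{-i\pi\theta}Z|$ over the factors of $B$ of phase greater than $\theta$ is at most $\mu$. Taking $\theta=0$ and $\theta=\frac12$ gives $|\Im Z(B)|\le\mu$ and $m(B)\le\Re Z(B)+3\mu$. Hence
\[
|Z(E)|\ge\tfrac12m(\pr E)+m(B),\qquad|\Im Z(\pr E)|\le\epsilon\,m(\pr E).
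\]
The first inequality bounds $\|W\|_\sigma$. By the second and Lemma~\ref{Bootstrap}, $\pr$ has amplitude $O(\epsilon)$. So $\sigma$ can be deformed by steps of uniform size, and it stays adapted by Lemma~\ref{Kernel}. This proves (b).

Let $F\in\cA$ be $\sigma_\cA$-semistable of phase $0$. By Lemma~\ref{Bootstrap}(a), its $\sigma$-factors outside an interval of size $O(\epsilon)$ about $0$ lie in $\cB$. The low ones vanish because $\Hom(\cA,\cB)=0$. The high ones form a truncation of $p^!F=TF[-1]$. This bounds $m_\sigma(F)$.

Given two adapted lifts and $E,E'$ as in Lemma~\ref{Unique}, both $\Hom(\pr E,\pr E')$ and $\Hom(p^*E,E')$ vanish. So $\Hom(E,E')=0$, which proves uniqueness. For (c), the central charges on $\cA'$ and $\cA$ differ by $Z_\cB\circ T$, and the glued conditions are adapted by inspection.
\end{proof}

\section{Open Weave}\label{Open}

We need large volume stability conditions with uniform estimates. The construction follows Li \cite{Li}, with $\bP^1$ in place of an elliptic curve. Related product constructions appear in \cite{Liu,LLL}, and the full support property is studied in \cite{Ch,GRRZ}.

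Let $A(X)\subset H^*(X,\bC)$ be the span of algebraic classes, graded by codimension. Fix a very ample line bundle $L$. Call $\sigma$ \emph{geometric} if $-\otimes L$ has amplitude in $[-\frac12,\frac12]$, and if $Z(\cO_x)=1$ and $\cO_x\in(-1,1)$ for all points $x$.

\begin{theorem}\label{LV}
Let $\cK$ be a cone spanned by finitely many globally generated classes. Let $\gamma$ range over a bounded subset of $1+A^{>0}(X)$. For $a\gg0$ and $w\in\NS(X)_\bC$ with $-\Im w\in aL+\cK$, the central charges $\int_X\gamma e^w\ch(-)$ have a continuous $\Pic(X)$-equivariant family of tame geometric lifts $\sigma_X(w,\gamma)$. The following holds uniformly as $a\to\infty$.
\begin{enumerate}
\item[(a)] Tensoring by a fixed vector bundle has amplitude $o(1)$ and increases masses by a bounded factor.
\item[(b)] For $\xi\in A^{>0}(X)$, the functional $\int_X\xi e^w\ch(-)$ has norm $o(1)$.
\item[(c)] For a subvariety $i:S\to X$, the functor $i_*$ preserves phases and masses after $\sigma_S(i^*w,1)$ and $\sigma_X(w,1)$ are moved by $o(1)$.
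\end{enumerate}
\end{theorem}

We call this the \emph{large volume family} and often abbreviate it to $\sigma_X$. The next lemma shows that it does not depend on choices.

\begin{lemma}\label{Geometric}
A geometric stability condition is determined by its central charge.
\end{lemma}

\begin{proof}
By the Koszul resolution, $E\otimes L^{-1}$ is an extension of sums of the $E\otimes L^j[-j]$, $j\ge0$. This gives the Bayer property of \cite{Li}:
\begin{equation}\label{Bayer}
E\le\phi\ \Longrightarrow\ E\otimes L^{-1}\le\phi .
\end{equation}
This uses only the bound on the amplitude and global generation of $L$.

Say that $s\in H^0(L)$ \emph{kills} $E$ if $s:E\to E\otimes L$ is zero. For a truncation $A\to E\to B$ we have $\Hom(A,B\otimes L[-1])=0$, so $s$ then kills $A$ and $B$. In particular, the factors of $\cO_x$ are supported at $x$ and have integer phases. Thus all sheaves of finite length lie in $\cP(0)$.

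Let $\sigma,\sigma'$ be geometric with the same central charge. We show that they agree on the objects killed by a subspace $I\subset H^0(L)$, by induction on the dimension of its base locus. The case of finite base locus was just treated. Otherwise, choose a pencil in $H^0(L)$ no member of which contains a positive-dimensional component of the base locus. Let $E,E'$ be as in Lemma~\ref{Unique}. For $s\ne0$ in the pencil, $E'\otimes\cO_{\{s=0\}}$ is killed by $I$ and $s$. Its phases are at most $\phi(E')+1$ for one condition by \eqref{Bayer}, and hence for the other by induction. So
\[
s:\Hom(E,E'\otimes L^{-1})\to\Hom(E,E')
\]
is bijective for every $s\ne0$ in the pencil. A determinant of positive size would have a root, so both spaces vanish. Apply Lemma~\ref{Unique}. The case $I=0$ is the lemma.
\end{proof}

\begin{notation}
For $f\in\Stab(\bP^1)$, let $f(n)$ be the central charge of $\cO(n)$, and $\psi_n$ its phase when it is stable. By \cite{Ok}, $\Stab(\bP^1)$ is simply connected. It is covered by the charts $U_n=\{\psi_{n+1}>\psi_n\}$ with coordinates $\log f(n)$, $\log f(n+1)$. Any two charts meet in the locus $\bH$ where, up to scaling, $f(n)=n+t$ with $\Im t<0$.

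Let $\pi:P\to X$ be the projectivization of a bundle $V$ of rank $2$. Put $F(n)=\pi^*F\otimes\cO(n)$ and $R_nM=\pi_*M(-n-1)$. The objects $F(n)$ form the kernel $\cD(n)$ of $R_n$. Given $\sigma$ on $X$, put
\[
Z_f=f(1)\,Z\circ R_0-f(0)\,Z\circ R_1 .
\]
\end{notation}

\begin{lemma}\label{Line}
Suppose that $V$ is trivial and $\sigma$ is arbitrary, or that $\sigma=\sigma_X$ with $a\to\infty$. In the first case all terms $o(1)$ below are zero. Over any compact subset of $\Stab(\bP^1)$, the charge $Z_f$ eventually has a continuous lift with the following properties.
\begin{enumerate}
\item[(a)] On $U_n$, the categories $\cD(n)$ and $\cD(n+1)$ are invariant. They carry $f(n)\sigma$ and $f(n+1)\sigma$ up to $o(1)$.
\item[(b)] $m(R_nM)=O(m(M))$ for each $n$.
\item[(c)] On $\bH$, the functor $-\otimes\cO(-1)[1]$ has amplitude $\ge-o(1)$.
\item[(d)] If $f(n)=n+t$ and $b=-\Im t\ge10$, then $\|\partial_tZ_f\|\le C/b+o(1)$ for an absolute constant $C$.
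\end{enumerate}
\end{lemma}

Theorem~\ref{LV} will use only the first case. Here and in Section~\ref{Shuttle} we suppress twists by line bundles from $X$, since their effect is $o(1)$.

\begin{proof}
Where $\psi_{n+1}-\psi_n>1+o(1)$, glue along $\langle\cD(n),\cD(n+1)\rangle$. This lift deforms to the region $\psi_{n+1}-\psi_n>1-\delta$ for an absolute $\delta>0$. Both categories stay invariant by Lemma~\ref{Kernel}. Proposition~\ref{Crossing} with $\cB=\cD(n)$ joins the regions for $n-1$ and $n$ through the locus where $|f(n)/f(n+1)|$ is small. It remains to fill in $\bH$. The part of $\bH$ already covered is connected.

Suppose that $\cD(n)$ is invariant for $n_0\le n\le n_1$, where $n_0<n_1$. Let $M$ be semistable of phase $\phi$. We have
\[
\Hom(F(n+1),M)=\Hom(F,R_nM),\qquad\Hom(M,F(n-1)[1])=\Hom(R_nM,F).
\]
Up to $o(1)$, these give
\begin{equation}\label{sector}
R_nM\in[\phi-1-\psi_{n-1},\ \phi-\psi_{n+1}]\qquad(n_0<n<n_1).
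\end{equation}
For $n=n_1$ the same holds with $\psi_{n_1}$ in place of $\psi_{n_1+1}$, because $F(n+1)$ is an extension of $(F\otimes V)(n)$ and $F(n-1)[1]$. For $n=n_0$ it holds with $\psi_{n_0}$ in place of $\psi_{n_0-1}$. All these intervals have length less than $1$. By Lemma~\ref{Kernel}, invariance persists along lifted paths in $\bH$. Applying this to consecutive pairs, we see that all $\cD(n)$ in any given finite range are invariant.

Suppose (b) fails along a sequence of semistable objects. Normalize by $m(R_0M)+m(R_1M)$ and pass to the limit, so that $Z_f(M)\to0$. By \eqref{sector}, $|Z(R_nM)|$ is comparable to $m(R_nM)$. The limit of $Z(R_nM)$ is affine in $n$, so it equals $cf(n)$ with $c\ne0$. Put $s_n=\psi_n+\psi_{n+1}$. Then \eqref{sector} says that $\phi-\arg(c)/\pi$ lies in $[s_n,1+s_{n-1}]$ modulo $2$. Two consecutive intervals lie in an interval of length $1$, so a single representative works for all $n$. But $s_n$ increases by more than $1$ over a long range, a contradiction. This proves (b), so the lift continues over $\bH$.

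By the resolution of the diagonal, $M(-1)[1]$ is an extension of $(R_nM)(n)[1]$ and $(R_{n+1}M)(n-1)[2]$. So \eqref{sector} gives (c).

For (d), put $x=\partial_tZ_f(M)/Z_f(M)$. Then $Z(R_nM)/Z_f(M)=1-(n+t)x+o(1)$. By \eqref{sector}, $\Im\bigl((n+t)^2x\bigr)\ge-b-o(1)$. Choose $n+\Re t$ near $0$ and near $\pm\sqrt3\,b$. The three vectors $(n+t)^2$ have size comparable to $b^2$ and are roughly $120^\circ$ apart. This bounds $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{LV}]
Apply Lemma~\ref{Line} repeatedly to trivial bundles, starting from a point. We get a family on $(\bP^1)^l$ over $\Stab(\bP^1)^l$. Where all gaps are large, it is glued from an exceptional collection of line bundles. So it is tame, and by uniqueness of lifts it is equivariant under twists and permutations. By symmetry, (d) holds in every variable $t_j$. Thus twisting by the $j$th hyperplane class moves the condition by $O(1/|\Im t_j|)$. Points are semistable of phase $0$, by induction and the beginning of the proof of Lemma~\ref{Geometric}.

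We use Polishchuk's criteria \cite[Section~2]{Po}, as in \cite{Li}. Let $f:Y\to Y'$ be finite. If $f$ is surjective and $f^*f_*$ has amplitude $\le0$, a stability condition on $Y$ induces one on $Y'$ through $f^*$. If $f_*f^*$ has amplitude $\ge0$, a condition on $Y'$ induces one on $Y$ through $f_*$.

For $f:(\bP^1)^n\to\bP^n$, the object $f^*f_*E$ is filtered by the permutations of $E$, twisted by inverses of globally generated line bundles \cite[Section~4]{Li}. By \eqref{Bayer}, our family descends to products of projective spaces.

Embed $X$ in such a product by globally generated bundles $L_j$. Choose them to span $\NS(X)_\bR$, to include the generators of $\cK$, and so that $L$ is a positive combination of all of them. Then $w=\sum t_jL_j$ with all $-\Im t_j\ge ca$. The sheaf $\cO_X$ is a summand of a finite complex of sums of line bundles ending with $\cO$ in degree $0$. So the second criterion applies for $a\gg0$. It gives a tame geometric condition with central charge $\int\gamma_0e^w\ch$, where $\gamma_0$ is a Todd class. The same embedding serves for $S$, which will give (c).

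Every vector bundle $W$ is a summand of a finite complex of sums of powers of $L$ in degrees $\le0$, and also of one in degrees $\ge0$. This proves (a). So the functionals $Z(-\otimes W)$ have bounded norm, which is the support property on $K_{\rm num}(X)$. Together with Lemma~\ref{Line}(d), it also proves (b) for $\xi$ in the ideal $(L)$.

Work modulo $(L)$ with real classes. The convex hull of the classes $\ch(W)/\rk W$ is a semigroup. Two consecutive high syzygies of a sheaf $G$ show that it contains $1\pm\epsilon\ch^{>0}(G)$ for small $\epsilon$. So it contains a neighborhood of $1$, and hence all of $1+A^{>0}$. Apply this to $1\pm k\xi$. By (a), for semistable $E$ the two numbers $1\pm kZ(\xi E)/Z(E)$ lie, up to $o(1)$, in a narrow sector about $\bR_{>0}$. Their sum is $2$, so $|Z(\xi E)/Z(E)|\le2/k$ eventually. This proves (b). Finally, (b) allows us to deform $\gamma_0$ to $\gamma$, and Lemma~\ref{Geometric} gives equivariance.
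\end{proof}

\begin{remark}\label{Product}
The construction can start from a tame condition $\rho$ on $\bP^k$ instead of a point. It gives conditions $\rho\boxtimes\sigma_X(w,\gamma)$ with the product central charge, continuous for $\rho$ in a compact set. If $\rho$ is in the large volume family, so is the product. If $\rho$ is glued from exceptional objects $E_j$, the product is glued from rescaled copies of $\sigma_X$ on the $E_j\boxtimes D^b(X)$. Indeed, in both cases the two families on $\bP^k\times(\bP^1)^l$ being compared agree where all gaps in the factors $\bP^1$ are large.
\end{remark}

\section{Shuttle}\label{Shuttle}

In this section we pass from the large volume family of a blow-up to Orlov's decomposition.

\begin{notation}\label{Blowup}
Let $i:S\to X$ be a subvariety of codimension $2$ which is the zero scheme of a section of a bundle $V$ of rank $2$. The blow-up $\pi:Y\to X$ is a divisor $\iota:Y\to P=\bP(V)$ of class $\cO(1)$. Its exceptional divisor has class $\cO(-1)$, inclusion $j$, and projection $p$ to $S$. Put $\cX=\pi^*D^b(X)$ and $\cS(n)=j_*p^*D^b(S)\otimes\cO(n)$. Define
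\[
M_0=\pi_*M,\qquad M_1=\pi_*M(-1),\qquad RM=p_*j^*M(-1).
\]
These functors have kernels $\cS(-1)$, $\cS(0)$ and $\cX$. There is a triangle $M_0\to M_1\to i_*RM$. Put $Z_t(M)=tZ_X(M_0)+(1-t)Z_X(M_1)$. This is $Z_f(\iota_*M)$ for $f(n)=n+t$, up to $o(1)$.
\end{notation}

\begin{proposition}\label{Axis}
Let $t$ range over a compact subset of $\{\arg t>-\pi\}\setminus[1,\infty)$ in the universal cover of $\bC^*$. For $a\gg0$, the charge $Z_t$ has a continuous lift for which $M_0$, $M_1$ and $RM$ have mass $O(m(M))$. For $\arg t\ge2\pi$ it is glued from $\sigma_X$ on $\cX$ and $t\sigma_S$ on $\cS(0)$, up to $o(1)$. For $-\pi<\arg t<0$ and $-\Im t$ large, it is geometric.

The same holds on $\{\arg t<0\}\setminus e^{-i\pi}[1,\infty)$, with gluing along $\langle\cS(0),\cX(1)\rangle$ for $\arg t\le-3\pi$.
\end{proposition}

\begin{proof}
All bounds on phases are up to $o(1)$. For $0<\arg t<\pi$, write $\arg t=\pi\alpha$ and $\arg(1-t)=-\pi\beta$. Then $\alpha,\beta>0$ and $\alpha+\beta<1$. The expected conditions on $\cX$, $\cS(0)$ and $\cS(-1)[1]$ are $\sigma_X$, $t\sigma_S$ and $(1-t)\sigma_S$. If the indicated categories are invariant with these conditions, then for $M$ semistable of phase $\phi$ we have
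\begin{equation}\label{three}
\begin{aligned}
\cX,\ \cS(0)&:\quad M_0\in[\phi-\alpha,\phi],\\
\cX,\ \cS(-1)&:\quad M_1\in[\phi,\phi+\beta],\\
\cS(0),\ \cS(-1)&:\quad RM\in[\phi+\beta,\phi+1-\alpha].
\end{aligned}
\end{equation}
The bounds $M_0\le\phi\le M_1$ and the last line follow from the adjunctions
\begin{gather*}
\Hom(\pi^*F,M)=\Hom(F,M_0),\qquad\Hom(M,\pi^*F)=\Hom(M_1,F),\\
\Hom(j_*p^*G,M)=\Hom(G,RM[-1]),\qquad\Hom(M,j_*p^*G(-1)[1])=\Hom(RM,G).
\end{gather*}
For the other two, note that $i^*$ has amplitude in $[0,2]$ by Theorem~\ref{LV}(c) and adjunction. By the sequence $0\to\cO(-1)\to V\to\cO(1)\to0$, the object $\pi^*F(-1)$ is an extension of $\pi^*(F\otimes V)$, $\pi^*F[-1]$ and $j_*p^*i^*F[-2]$. So its phases are at most $\phi(F)+\alpha$. Likewise, $\pi^*F(1)$ is an extension of $\pi^*(F\otimes V)$, $\pi^*F[1]$ and $j_*p^*i^*F(-1)[1]$. So its phases are at least $\phi(F)-\beta$. Now use $\Hom(M,\pi^*F(-1))=\Hom(M_0,F)$ and $\Hom(\pi^*F(1),M)=\Hom(F,M_1)$.

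The gap of $\langle\cX,\cS(0)\rangle$ is $\arg(t)/\pi$. Glue where it exceeds $1$, and deform to $\alpha=1-\delta$ for a small absolute $\delta$. Both blocks stay invariant. By \eqref{three} and Lemma~\ref{Kernel}, $\cS(-1)$ is then invariant too. It carries the expected condition by Lemma~\ref{Unique}, because $j_*p^*G(-1)[1]$ is an extension of $j_*p^*G[-1]$ and $\pi^*i_*G$, whose phases are close to $\phi(G)$.

All intervals in \eqref{three} have length less than $1$, so invariance persists for $0<\arg t<\pi$. The two summands of $Z_t(M)$ have phases in $[\phi,\phi+\alpha]$ and $[\phi-\beta,\phi]$. This bounds the masses of $M_0$ and $M_1$, and hence of $RM$. So the lift continues over this half-plane.

Just above the interval $(0,1)$, both $\alpha$ and $\beta$ are small. On $P$, the object $\iota_*M$ is an extension of $M_0(0)$ and $M_1(-1)[1]$. So $\iota_*$ has small amplitude with respect to the condition of Lemma~\ref{Line}. The functor $\iota_*\iota^*$ is an extension of the identity and $-\otimes\cO(-1)[1]$. By Lemma~\ref{Line}(c), Lemma~\ref{Bootstrap} applies near the interval and in the lower half-plane. Thus the amplitude of $\iota_*$ stays small along any lifted path there. Lemma~\ref{Line}(b) then bounds the masses, so the lift continues.

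On $P$, twisting by $\cO(1)$ moves the condition by $O(1/|\Im t|)$, and twisting by a line bundle from $X$ moves it by $o(1)$. Points lie in $[\psi_0,1+\psi_{-1}]$. So the condition on $P$ is geometric for $-\Im t$ large. The same follows for $Y$ by Lemma~\ref{Bootstrap}(a), since $\iota_*$ is conservative.

For the second domain, start from $\langle\cS(-1),\cX\rangle$, exchange the roles of $M_0$ and $M_1$, and tensor the result by $\cO(1)$.
\end{proof}

\section{Pattern Draft}\label{Draft}

Quantum cohomology supplies one holomorphic central charge that fits all the preceding models.

\begin{notation}
We use the big quantum product $*_\tau$ on even cohomology, with Novikov variables absorbed by the divisor equation. It \emph{converges} if for every bounded set $B$ it converges absolutely on $B-\omega-\Nef(X)$ for some ample $\omega$. By the dimension axiom, it suffices to check this for one open set $B$. Let $\mathcal E$ be the Euler field and $\mu$ the grading operator. Iritani's $\widehat\Gamma$-integral structure \cite{I2} attaches to an object $E$ the flat section
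\[
s_E=\sL(\tau,z)z^{-\mu}z^{c_1(X)}v(E),\qquad v(E)=\widehat\Gamma_X\cup(2\pi i)^{\deg}\ch(E).
\]
Put $Z^\alpha_{\tau,z}(E)=(2\pi i)^{-\dim X}(\alpha,s_E)$ and $Z_{\tau,z}=Z^1_{\tau,z}$. These have the following standard properties.
\begin{enumerate}
\item[(Q1)] $z\partial_\alpha s_E=-\alpha*s_E$ and $z\partial_zs_E=(z^{-1}\mathcal E*{}-\mu)s_E$. The pairing of flat sections at opposite values of $z$ is the Euler form, up to a constant.
\item[(Q2)] Tensoring by a line bundle $M$ translates $\tau$ by $-2\pi i\,c_1(M)$.
\item[(Q3)] Up to a positive factor, $Z^\alpha_{\tau,z}=Z^{z^{\deg}\alpha}_{\tau^z,1}$, where $\tau^z=z^{\deg-1}\tau-c_1(X)\log z$.
\end{enumerate}

For stability conditions we take $\tau\in A(X)$ and $z>0$. Gromov--Witten classes are algebraic, so all of this descends to the quotient $\bar A(X)$ of $A(X)$ by numerical equivalence. The $Z^\alpha$ span all functionals.

Let $\tau$ differ from $-2\pi iw$ by a bounded class of positive degree, with $w$ as in Theorem~\ref{LV}. Then $Z^\alpha_{\tau,1}=\int\gamma_\alpha e^w\ch$ with $\gamma_\alpha$ bounded, and the constant term of $\gamma_1$ tends to $1$. So the large volume family lifts $Z_{\tau,z}$ whenever $\tau^z$ has this form, and there $\|Z^\alpha_{\tau,z}\|=O(z^{\deg\alpha})$.
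\end{notation}

\begin{notation}\label{Elementary}
An \emph{elementary morphism} $\pi:Y\to X$ is a blow-up as in Notation~\ref{Blowup} or a projection $X\times\bP^k\to X$. Let $h=c_1(\cO(1))$, and let $p_i$ be ample classes forming a basis of $\NS(X)$ modulo torsion. Write the parameter of $Y$ as $\tau+\sum p_i\log Q_i+h\log q$, and put $y=(Q,\tau)$. We use decompositions into blocks $\cA_j\simeq D^b(X_j)$, where $X_j$ is $X$ or $S$, and attach a sector to each.

For the blow-up, put $\lambda=q$, $\cA_{2n}=\cX(n)$ and $\cA_{2n+1}=\cS(n)$. For $X\times\bP^1$, put $\lambda=q^{1/2}$ and $\cA_n=\cD(n)$. In these \emph{two-block cases}, the sector of $\langle\cA_n,\cA_{n+1}\rangle$ is $\arg(\lambda/z)\in[n\pi-\delta,(n+1)\pi+\delta]$ for a small $\delta>0$.

For $k\ge2$, fix a general $q$. We assume given a full exceptional collection $E_j$ on $\bP^k$ whose flat sections behave like $e^{-u_j/z}$ on the sector $|\arg z|\le\pi/2$, where the $u_j$ are the eigenvalues of $\mathcal E*$. Put $\cA_j=D^b(X)\boxtimes E_j$.
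\end{notation}

\begin{proposition}\label{Decomposition}
The quantum cohomology of $Y$ converges if and only if that of every $X_j$ does. In this case, for $|q|=1$ and small $y$, there is a holomorphic change of coordinates $y\mapsto(Q,(\tau_j))$ respecting algebraic classes. There are isomorphisms
\[
\Theta(y,z)=(\Theta_j):\bar A(Y)\to\textstyle\bigoplus\bar A(X_j),
\]
holomorphic in $y$, such that on the sector
\[
Z^\alpha_Y(E)=Z_{X_j}^{\Theta_j\alpha}(E)\qquad(E\in\cA_j).
\]
The parameter of $X_j$ is $\tau_j+\sum p_i\log Q_i$. Moreover, $\Theta=\Theta(y,0)+O(z)$, and $\Theta(y,0)$ is an isomorphism of modules over the isomorphism of quantum rings $(d\tau_j)$.
\end{proposition}

Write $u_j(y)$ for the constant term of $\tau_j$. In the two-block cases, $u_n(0)-u_{n+1}(0)$ is a positive multiple of $(-1)^n\lambda$. The class $\Theta_j(0,0)1$ generates $\bar A(X_j)$ as a module, so its constant term is nonzero.

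\begin{proof}
The main theorems of \cite{I3,IK} give a formal invertible change of coordinates and a homogeneous isomorphism $\Psi(y,z)$ from the quantum connection of $Y$ to the sum of those of the $X_j$. By homogeneity, $\Psi$ is a power series in $y$ and $z$ for fixed $q$. We also use their leading terms at $y=0$ as $q\to\infty$.

For the blow-up, write classes as $\pi^*s'+j_*p^*s''$. Then $\Psi=\mathrm{diag}(1,c)+O(q^{-1})$ with $c\ne0$. The parameters of $X$ and $S$ are $O(q^{-1})$ and $-q-c_1(V)\log(e^{-\pi i}q)+O(q^{-1})$. For the product, the leading term is the projection onto the eigenspaces of $h*$, up to scalars, and $\tau_j-u_j\to0$.

\emph{Step 1: the point $y=0$.} Here the target is a sum of regular singular connections twisted by distinct exponentials. So $\Psi(0,z)$ has analytic lifts $\Psi_\pm$ on our sector and on the opposite one \cite{Bal}. We claim that $\Psi_+s_E$, for $E\in\cA_j$, is a fixed multiple of the flat section of $E$ on $X_j$. Since $\Psi_+s_E$ is flat, it suffices to compare leading terms as $q\to\infty$ at $z=1$.

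For the product this follows from the K\"unneth formula. On $\bP^1$ we have
\begin{equation}\label{Bessel}
Z(\cO(n))=(\pi i)^{-1}K_0(2e^{-\pi in}\lambda),
\end{equation}
and the asymptotic expansion of the Bessel function $K_0(x)$ holds for $|\arg x|<3\pi/2$.

For the blow-up the calculation is of the kind made in \cite{ShS}. The equations are
\[
q\partial_qs'=-i_*s'',\qquad q\partial_qs''=i^*s'+(c_1(V)+q)s''.
\]
Let $n_1,n_2$ be the Chern roots of $V$. Then $\widehat\Gamma_Y=\widehat\Gamma_X\,\Gamma(1-h)\prod\Gamma(1+h+n_i)/\Gamma(1+n_i)$. The solutions asymptotic to $q^{-h}v(E)$ as $q\to0$ are
\[
s''=\int_{\Re\xi=1/2}q^{-\xi}g(\xi)\,d\xi,\qquad s'=s'_\infty+i_*\int_{\Re\xi=1/2}q^{-\xi}g(\xi)\frac{d\xi}\xi ,
\]
with the following data, as one checks by shifting the contour to the left:
\begin{align*}
E=j_*p^*G:&\quad s'_\infty=0,&g&=v(G)\,e^{\pi i\xi}\,\Gamma(\xi+n_1)\Gamma(\xi+n_2)/\Gamma(\xi),\\
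E=\pi^*F:&\quad s'_\infty=v(F),&g&=-\frac{i^*v(F)}{2\pi i}\,\Gamma(1-\xi)\prod\frac{\Gamma(\xi+n_i)}{\Gamma(1+n_i)}.
\end{align*}
In the second case the integrals are $O(q^{-1/2})$ for $|\arg q|<3\pi/2$. In the first they are Whittaker functions of $x=e^{-\pi i}q$. For $|\arg x|<3\pi/2$ we have $s''\sim2\pi i\,e^{-x}x^{c_1(V)}v(G)$, and $s'$ is smaller by a factor $x$. Together with (Q2), this proves the claim. In particular, a fiber $\ell$ of $p$ has
\begin{equation}\label{Eone}
Z(\cO_\ell)=E_1(x)/2\pi i,\qquad E_1(x)=\int_x^\infty e^{-u}\,du/u .
\end{equation}

\emph{Step 2: small $y$.} Suppose one side converges, and use its coordinates. Let $\sL_2$ be its fundamental solution and $\sL_1$ that of the other side. Remove the factors $Q^{-p/z}$ and normalize both to be $1$ at $y=0$. After inverting $\Psi$ if necessary, we have $\Psi(y,z)\sL_1=\sL_2\Psi(0,z)$. So the Taylor coefficients in $y$ of $G_\pm=\sL_2\Psi_\pm\sL_1^{-1}$ are bounded as $z\to0$ in the sectors.

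Cut the $z$-sphere along the unit circle and along the diameter separating the sectors. Then $(G_+,G_-,\sL_1^{-1})$ is a formal solution of a Riemann--Hilbert problem normalized at $z=\infty$. The jumps are $\sL_2\Psi_\pm$ on the half-circles and $\sL_2\Psi_+\Psi_-^{-1}\sL_2^{-1}$ on the diameter.

Along rays in $y$, the connection matrix is $z^{-1}(\sum p_i\cup{}+O(|y|))$. Conjugating by $|y|^{c\mu}$ for a small $c>0$ and applying Gronwall's inequality gives $|\sL_2^{\pm1}|\le|z|^{-C}\exp(C|y|^c/|z|)$. On the diameter, $\Psi_+\Psi_-^{-1}-1$ is $O(e^{-c'/|z|})$. Hence for small $y$ the jump is exponentially close to $1$ near $z=0$, and all jumps are close to their values at $y=0$. So the problem has a solution holomorphic in $y$.

By Liouville's theorem, applied order by order, its Taylor series is the formal solution. Thus $\sL_1$ converges. The change of coordinates is read off from the coefficient of $z^{-1}$ in $\sL_1^{-1}1$. So it converges, and so does the other quantum product.

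By Step~1, $G_+$ matches the flat sections $s_E$. For algebraic parameters the jumps preserve algebraic classes and numerical equivalence, and hence so does the solution. Take $\Theta$ to be the transpose of the resulting map $\bigoplus\bar A(X_j)\to\bar A(Y)$, up to the constants of Step~1. Compatibility with the connections gives the assertion at $z=0$.
\end{proof}

\begin{lemma}\label{Annulus}
Consider a two-block case with convergent quantum cohomology, and fix $R\gg0$. For $z=1$ and $y$ small enough, the large volume family of $Y$ continues over $R^{-1}\le|q|\le R$, for all $\arg q$. At $|q|=R$, $\arg\lambda=\pi/2$, it is glued along $\langle\cA_0,\cA_1\rangle$ from rescaled large volume conditions.
\end{lemma}

\begin{proof}
The central charge is $\int\gamma e^{\pi^*w}\ch$ with $\gamma$ bounded. By Theorem~\ref{LV}(b) and the mass bounds, it is a small perturbation of the charge of Lemma~\ref{Line} or Proposition~\ref{Axis}, with $f$ given by \eqref{Bessel} or $t$ by \eqref{Eone}. We check that these parameters lie in the allowed domains over one period of $\arg q$.

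We have $K_0(x)=e^{-x}\int_0^\infty e^{-u}u^{-1/2}(u+2x)^{-1/2}du$. So $\arg K_0(x)$ is negative for $0<\arg x\le\pi$ and positive for $-\pi\le\arg x<0$. Hence $f\in U_0$ for $0\le\arg\lambda\le\pi$.

Let $-\pi\le\arg x\le0$. The formula $E_1(x)=e^{-x}\int_0^\infty e^{-u}(u+x)^{-1}du$ shows that $E_1(x)\ne0$ and $\arg E_1(x)\ge|\Im x|$. Thus $\arg t\ge-\pi/2$. If $\arg t=0$, then $|\Im x|\le\pi/2$, and so
\[
2\pi t=\Im E_1(x)=-\arg x+\int_0^1e^{-u\Re x}\sin(u\Im x)\frac{du}u\le\pi .
\]
So $t$ lies in the first domain of Proposition~\ref{Axis}. By conjugation it lies in the second for $0\le\arg x\le\pi$.

For $|q|=R^{-1}$ the model conditions are geometric. They remain so after the $o(1)$ deformation to a charge of the form $\int e^{\pi^*w+t'h}\ch$. By Lemma~\ref{Geometric} and uniqueness of lifts, our families continue the large volume family. In particular, they fit together and extend to all $\arg q$ by (Q2). For $\arg\lambda=\pi/2$ the gap tends to infinity with $R$.
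\end{proof}

\section{Fulling}\label{Fulling}

In this section we define the class $\cR$ and prove the following theorem.

\begin{theorem}\label{ElementaryTheorem}
Theorem~\ref{General}(a) holds. For an elementary morphism, $Y\in\cR$ implies that all $X_j\in\cR$ and $\bb(Y)=\sum\bb(X_j)$. In the two-block cases, $X_0,X_1\in\cR$ implies $Y\in\cR$.
\end{theorem}

For general $\tau$, let $\chi_i$ be the distinct characters of $(\bar A(X),*_\tau)$. Put
\[
\nu(\alpha)=\textstyle\prod_i(\alpha-\chi_i(\alpha)).
\]
This nilpotent element is polynomial in $\alpha$. It is locally bounded in $\tau$, so it extends holomorphically to all $\tau$. For a lift $\sigma_{\tau,z}$ of $Z_{\tau,z}$ we consider the estimates
\begin{equation}\label{Estimates}
\|Z^\alpha_{\tau,z}\|\le C,\qquad\|Z^{\beta*\nu(\alpha)}_{\tau,z}\|\le Cz\qquad(|\alpha|,|\beta|\le1).
\end{equation}

Let $\Pi\subset\NS(X)$ be a subgroup containing $K_X$ and an ample class $L$. Call $(\tau,z)$ \emph{$\Pi$-accessible} if the large volume family continues to $\tau+i\Pi_\bR$ over the tube of a path in $\tau+\Pi_\bR$. By Theorem~\ref{Tube}, the resulting $\sigma_{\tau,z}$ is also the continuation along the ray $\tau-\bR_{\ge0}L$.

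\begin{definition}
A variety is \emph{liftable} if its quantum cohomology converges and the following holds. For every bounded $B\subset A^{>0}(X)$ there is an ample $\omega$ such that all points of $(B-\omega-\Nef(X))\times(0,1]$ are $\NS(X)$-accessible and satisfy \eqref{Estimates} with a single constant.
\end{definition}

The next proposition is the point of the paper: control near one point gives control in all directions.

\begin{proposition}\label{Hartogs}
Suppose the quantum cohomology of $X$ converges. Let $B_0\subset A^{>0}(X)$ be an open ball in its domain of absolute convergence. Suppose that $(B_0+i\Pi_\bR)\times(0,z_0]$ is $\Pi$-accessible and satisfies \eqref{Estimates}. Then $X$ is liftable.
\end{proposition}

\begin{proof}
By (Q3) we work with the charges $Z_{\tau,1}$. Let $c$ be the center of $B_0$, and let $v_k$ be a basis of $A^{>0}(X)$ with $\deg v_k=d_k+1$. Fix $z\le z_0$ and consider the points
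\[
c^z+\eta+\textstyle\sum\zeta_kv_k,\qquad\eta\in\Pi_\bC .
\]
They form a tube in the coordinates $(\eta,\log\zeta_k)$, and the domain of absolute convergence has convex base. The set $\Omega$ of Theorem~\ref{Tube} contains the points
\[
\Re\eta=0,\ \ |\zeta_k|\le\epsilon z^{d_k}\qquad\text{and}\qquad\Re\eta=c_1(X)\log z-aL,\ \ |\zeta_k|\le R .
\]
The first are given by the hypothesis. The second are at large volume, for any $R$ and for $a$ depending only on $R$.

So $\Omega$ contains the midpoints, where $|\zeta_k|\le(\epsilon R)^{1/2}z^{d_k/2}$. For large $R$ these include all points $\tau^{\sqrt z}$ with $\tau\in B-aL/2$ and all $\zeta_k\ne0$. Expand \eqref{Estimates} in the coordinates of $\alpha$ and $\beta$. By (Q3), it says that finitely many holomorphic functionals have norms $O(z^e)$ at the first points, for certain exponents $e$. Their norms are $O(1)$ at the second points. By convexity they are $O(z^{e/2})$ at the midpoints, which is \eqref{Estimates} for $\sqrt z$. These bounds extend the lift across $\zeta_k=0$. After increasing $a$, the remaining values of $z\le1$ are at large volume.

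Enlarge $B$ so that (Q2) gives full tubes over $\NS(X)_\bR$. Fix $\tau$ and $z$, and apply Theorem~\ref{Tube} to $\tau+\NS(X)_\bC$. The convex set $\Omega$ contains a large volume ray in every anti-ample direction, and the norms are bounded on that ray. So $\Omega$ is stable under subtracting nef classes, and the convex functions of Theorem~\ref{Tube} do not increase in these directions.
\end{proof}

Let $X$ be liftable, and put $u_i=\chi_i(\mathcal E)$. Flatness gives $du_i=\chi_i$. Call $\tau$ \emph{generic} if the number of characters is maximal and the $\Im u_i$ are distinct. Let $e_i$ be the idempotents.

We recall the block diagonalization of the equation in $z$ \cite{Bal} (compare \cite{SS}). The space of flat sections is $\bigoplus V_i$, where $V_i$ consists of the sections bounded by $|e^{-u_i/z}|e^{o(1/|z|)}$ for $|\arg z|\le\pi/2$. For $s\in V_i$, $j\ne i$ and $z>0$ we have
\begin{equation}\label{offdiagonal}
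|e_j*s|=O(z)|s|.
\end{equation}
This is locally uniform in $\tau$, and it remains true slightly beyond a wall $\Im u_i=\Im u_j$ with $u_i\ne u_j$. By (Q1), the $V_i$ are semiorthogonal for the Euler form in the order of decreasing $\Im u_i$. Across a simple wall with $\Re u_j>\Re u_i$, only $V_i$ changes, and $V_i+V_j$ is preserved.

\begin{definition}
A \emph{splitting} at a generic point $\tau$ is a semiorthogonal decomposition with blocks $\cC_i$, in the order of decreasing $\Im u_i$, with two properties. First, $s_E\in V_i$ for $E\in\cC_i$. Second, $\sigma_{\tau,z}$ is glued along it for all small $z$. The class $\cR$ consists of the liftable varieties that have a splitting at some generic point.
\end{definition}

A splitting is unique, since $\cC_i$ is generated by the stable objects with $s_E\in V_i$. The next proposition produces the braid and shows that $\bb(X)$ is well defined.

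\begin{proposition}\label{Braid}
If $X\in\cR$, there is a splitting at every generic point. Any two are related by mutations.
\end{proposition}

\begin{proof}
Join two generic points by a path on which the $u_i$ stay distinct and which crosses only simple walls, transversally. The elements $(\alpha-\chi_i(\alpha))e_i$ are combinations of the $\beta*\nu(\alpha')$ with locally bounded coefficients. So (Q1), \eqref{Estimates} and \eqref{offdiagonal} give, for $s_E\in V_i$,
\begin{equation}\label{slow}
\bigl|d\bigl(e^{u_i/z}Z(E)\bigr)\bigr|\le C\,|e^{u_i/z}|\,m(E)\,\bigl(|d\tau|+|d\log z|\bigr).
\end{equation}
Hence, while $\sigma$ is glued, the rescaled conditions $e^{u_i/z}\sigma|_{\cC_i}$ stay within $O(\log1/z)$ of fixed tame conditions. So $\sigma$ stays glued as long as all $|\Im(u_i-u_j)|\ge z^{1/2}$.

Now cross a wall with $\Re u_j>\Re u_i$. The crossing interval has length $O(z^{1/2})$, so $\sigma$ moves by $O(z^{-1/2})$. It therefore stays glued along the decomposition in which the adjacent blocks $\cC_i$ and $\cC_j$ are merged.

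Apply Proposition~\ref{Crossing} to the merged block with $\cB=\cC_j$. Initially $\epsilon$ is exponentially small in $1/z$. While the lift is adapted, \eqref{slow} and Proposition~\ref{Crossing}(a) show that both rescaled conditions have bounded speed. So $\epsilon$ stays small and the lift stays adapted. On the far side it is glued along the mutated decomposition by Proposition~\ref{Crossing}(c). By semiorthogonality, the new block has its flat sections in the new $V_i$. Its rescaled condition is again within $O(\log1/z)$ of a fixed one, so we can continue.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ElementaryTheorem}]
Let $K_X$ be semiample, and include it in $\cK$. If $\tau$ is at large volume, so is $\tau^z$ for all $z\le1$. By the dimension axiom, the nilradical of the quantum ring is $\bar A^{>0}(X)$. So \eqref{Estimates} holds and there is a single character. Proposition~\ref{Hartogs} gives Theorem~\ref{General}(a).

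Now consider an elementary morphism. Convergence is settled by Proposition~\ref{Decomposition}. Take $|q|=1$, $y$ small and $z\le z_0$. Call $y$ \emph{deep} if $|Q|=\max|Q_i|\le z^l$, for a large fixed $l$.

\emph{Step 1: estimates.} For deep $y$, all $X_j$ are at large volume, and the charges $Z^{\Theta_j1}$ have lifts $\rho_j$. The conditions $e^{u_j(y)/z}\rho_j$ are within $O(\log1/z)$ of large volume conditions for a common $w$. Up to twists, shifts and sums, the functors between the blocks are the identity, $i_*$ and $i^*$. By Theorem~\ref{LV} and the Koszul resolution of $\cO_S$, they have bounded amplitude at large volume and increase masses by a bounded factor.

Suppose a functional is holomorphic in $Q$, has bounded norm, and has norm $O(z)$ for deep $y$. By Lemma~\ref{Subharmonic} and the three-circles theorem, its norm is
\begin{equation}\label{decay}
O(|Q|^{1/l}+z).
\end{equation}

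Now scale $Q$ up from a deep point, with the $\tau_j$ fixed. Suppose that $\rho_j$ continues and that the $Z^\alpha$, $\alpha\in A^{>0}(X_j)$, satisfy \eqref{decay}. The constant term of $p_i*\Theta_j1$ is $O(|Q|)$. By (Q1), $\rho_j$ moves by a total distance
\[
O(|Q|^{1/l}/z+\log1/z).
\]
For $y$ small enough, this is negligible compared with $|u_i-u_j|/z$. So the gap is at least $c/z$ when $\arg\lambda\in[n\pi+\delta,(n+1)\pi-\delta]$, and at the chosen $q$ when $k\ge2$. When $\arg\lambda$ is within $\delta$ of $\pi\bZ$, we have $\epsilon\le e^{-c/z}$ for the lighter block $\cB$.

Finally, $\nu_Y$ is the product of the polynomials defining the $\nu_{X_j}$. So $\Theta_j(\beta*\nu_Y(\alpha))=\beta'*\nu_{X_j}(\alpha')+O(z)$ with $\alpha',\beta'$ bounded. Conversely, every such element arises in this way: take the other components of $\alpha$ to be large scalars. Thus \eqref{Estimates} passes between $Y$ and the blocks in both directions.

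\emph{Step 2: ascent.} Let $X_0,X_1\in\cR$ in a two-block case. Apply \eqref{decay} to their families. It shows that $Z^{\Theta_j1}$ is a small perturbation of a multiple of $Z^1$. So the $\rho_j$ exist for all small $y$, and Step~1 applies.

Glue inside the sectors, and use Proposition~\ref{Crossing} near the rays $\arg\lambda\in\pi\bZ$. The mutation $\cA_{n-1}\simeq\cA_{n+1}$ is a twist followed by a shift. So consecutive lifts agree for deep $y$, for a suitable choice of arguments, and hence for all $y$. We obtain a lift for all $\arg q$. It satisfies \eqref{Estimates} by Proposition~\ref{Crossing}(a).

By (Q3) and Lemma~\ref{Annulus}, this lift continues the large volume family of $Y$ when $z=z_0$ and $Q$ is very small. Any other point is reached by first decreasing $z$ and then increasing $Q$. Along this path we keep the part of $\tau^z$ of degree at least $2$ constant, which only requires smaller $\tau$. So all these points are $\NS(Y)$-accessible, and $Y$ is liftable by Proposition~\ref{Hartogs}. At a generic point with $\arg\lambda=\pi/2$, the splittings of $X_0$ and $X_1$ combine into a splitting of $Y$.

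\emph{Step 3: descent.} Let $Y\in\cR$. Fix $\arg\lambda=\pi/2$, or the chosen $q$. The classes $\pi^*p_i$ are nef. So by (Q3), the family of $Y$ exists for all small $y$ and $z$ and satisfies \eqref{Estimates}. It is glued from the $\rho_j$ at one deep point, by Lemma~\ref{Annulus} in the two-block cases. For $k\ge2$ this follows from Remark~\ref{Product}, where we take the $E_j$ from a splitting of $\bP^k$. By uniqueness of lifts, it is glued at all deep points.

Apply \eqref{decay} to the sections $\Theta^{-1}\alpha$, $\alpha\in A^{>0}(X_j)$. By Step~1, the family stays glued as $Q$ grows to a small size independent of $z$. So the $\rho_j$ continue and satisfy \eqref{Estimates}. By \eqref{decay} they deform to lifts of $Z^1$. Proposition~\ref{Hartogs} applies to $X_j$, with $\Pi$ the image of $\NS(X)$, which contains $K_S=K_X+c_1(V)$. So $X_j$ is liftable.

By Proposition~\ref{Braid}, $Y$ has a splitting at a generic point of this region. Every stable object lies in one of its blocks $\cC_i$ and in one $\cA_j$, and the space $V_i$ determines $j$. So the splitting refines the decomposition by the $\cA_j$. Its gaps tend to infinity, so it survives the deformation to $Z^1$. This gives splittings of the $X_j$ and the formula for $\bb(Y)$.
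\end{proof}

For $k\ge2$ the theorem is thus applied once we know that $\bP^k\in\cR$ with exceptional blocks. This is proved below, before it is needed.

\section{Unpicking}\label{Unpicking}

In this section we prove parts (b) and (c) of Theorem~\ref{General} by induction on the dimension $n$ of the total space. Assume both in smaller dimension. For $\dim X=n$ and $S\in\cR$, call the pair $(X,S)$ \emph{good} if (c) holds for it. Disconnected centers are blown up one component at a time.

For $S\subset Y\subset X$, let $Y'$ be the strict transform of $Y$ in $\Bl_SX$, and $S'$ the preimage of $S$ in $\Bl_YX$. Then $\Bl_{Y'}\Bl_SX=\Bl_{S'}\Bl_YX$. If $S,Y\in\cR$, then $S',Y'\in\cR$ by induction, and the two routes predict the same value of $\bb$. Hence, if three of the pairs
\begin{equation}\label{square}
(X,S),\qquad(\Bl_SX,Y'),\qquad(X,Y),\qquad(\Bl_YX,S')
\end{equation}
are good, so is the fourth.

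\begin{definition}
Let $Y\subset X$ be a subvariety. A smooth connected divisor $S\subset Y$ is \emph{cut from $X$} if there is an effective divisor $D\subset X$, disjoint from $S$, such that $\cO_Y(S)$ agrees on $Y\setminus D$ with a line bundle from $X$. A \emph{flag} is a chain of subvarieties, each cut from $X$ in the preceding one.
\end{definition}

\begin{lemma}\label{Flag}
If $X\supset Y_1\supset\dots\supset Y_c=S$ is a flag with $Y_k\in\cR$ for $k\ge2$, then $(X,S)$ is good.
\end{lemma}

\begin{proof}
Let $c=2$, and let $\cO_{Y_1}(S)\simeq M$ away from $D$. On $X\setminus D$, the fiber product of $I_S$ and $M^{-1}$ over $M^{-1}|_{Y_1}$ is a locally free extension of $I_S$ by $M^{-1}(-Y_1)$. Its class comes from $\Ext^1_X(I_S,M^{-1}(kD-Y_1))$ for $k\gg0$. The corresponding extension is locally free on all of $X$. So $S$ is the zero scheme of a section of a bundle of rank $2$, and Theorem~\ref{ElementaryTheorem} applies.

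For $c>2$, use \eqref{square} with $Y=Y_{c-1}$. The second and third pairs have flags of length $c-1$. The fourth has a flag of length $2$ through the exceptional divisor.
\end{proof}

\begin{lemma}\label{MakeFlag}
Let $S\subsetneq B\subset X_0$ be varieties. After blowing up a sequence of proper subvarieties of $S$ with ample canonical class, and taking strict transforms, there is a flag from $B$ to $S$ in $X_0$. Its intermediate members are obtained by such blow-ups from varieties with ample canonical class.
\end{lemma}

\begin{proof}
Suppose the flag has been constructed down to $Y$, in which $S$ has codimension $e$. At each step, $H$ is very ample on the current $X_0$, $k\gg0$, and $\Delta$ is the new exceptional divisor. All centers below have ample canonical class by adjunction.

Let $e\ge2$. Blow up the zeros of a general section of $N^*_{S/Y}(kH)$. The new conormal bundle has the line subbundle $M^{-1}|_S$, where $M=\cO(kH-2\Delta)$. Let $x$ be the corresponding section of $I_S/I_S^2\otimes M$.

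Choose new $H$ and $k$, and a general $f\in H^0(kH)$. Lift $xf$ to $x'\in H^0(Y,I_S\otimes M(kH))$. Blow up $S\cap\{f=0\}$, which has codimension $e+1$ in $Y$. The section $x'f^{e-1}$ and the sections of $I_S^{e+1}\otimes M(ekH)$ span a linear system of class $M+ekH-(e+1)\Delta$. Its base locus is the strict transform of $S$, along which the first section has nonzero differential. So a general member is smooth and connected, and it contains $S$. Its canonical class is the restriction of
\[
\bigl(K_Y+M+(e-1)kH\bigr)+(kH-\Delta),
\]
where the first term is pulled back. This class is ample. Take this member as the next variety in the flag.

Let $e=1$. A general section of $I_S(kH)$ on $Y$ has divisor $S+S^*$. Blow up $S\cap S^*$ to separate the two parts. Then take a general hypersurface $D\supset S^*$ of high degree in $X_0$ and blow up $D\cap S$. The strict transform of $D$ shows that $S$ is cut from $X_0$.
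\end{proof}

\begin{proof}[Proof of Theorem~\ref{General}]
For (c) we prove a more general statement. Let $g:X\to X_0$ be a morphism and $B\subset X_0$ a subvariety. Suppose that the scheme $g^{-1}B$ is $X$ or a divisor, and that it is an iterated projective bundle over $B$. We claim that $(X,g^{-1}S)$ is good for every $S\subsetneq B$ in $\cR$. The case $X=X_0=B$ is (c).

Argue by induction on $\dim S$. Let $S_1\subsetneq S$ have ample canonical class, and consider \eqref{square} for $g^{-1}S_1\subset g^{-1}S$. The first pair is good by induction. So is the fourth, with $S$ in the role of $B$. Hence we may replace $X_0$ and $X$ by their blow-ups along $S_1$ and $g^{-1}S_1$, which preserves the hypotheses. By Lemma~\ref{MakeFlag}, we may assume that there is a flag from $B$ to $S$. Its preimage is a flag in $X$, whose members of codimension at least $2$ are in $\cR$ by induction on $n$. Apply Lemma~\ref{Flag}.

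For (b), blow up zeros of general sections of very positive twists of $V$ and of its successive quotients. This makes $V$ filtered by line bundles. Next perform elementary transformations along smooth, sufficiently ample divisors. They replace a line subbundle $M$ by $M(D)$, which splits the filtration. Further transformations in both directions make each summand trivial. All these operations change $\bP(V)$ by blow-ups and blow-downs along projective bundles over varieties with ample canonical class. By (c) and induction, it suffices to treat $X\times\bP^k$.

The case $k=1$ is Theorem~\ref{ElementaryTheorem}, so (b) holds in rank $2$. In general, the blow-up of $X\times\bP^k$ along $X\times\{\rm pt\}$ is a $\bP^1$-bundle over $X\times\bP^{k-1}$. So $X\in\cR$ implies $X\times\bP^k\in\cR$, with the stated $\bb$. In particular, $\bP^k\in\cR$ and its blocks are exceptional. The converse now follows from Theorem~\ref{ElementaryTheorem}.
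\end{proof}

\section{Whole Cloth}\label{Cloth}

In this final section we prove Theorem~\ref{Main}. Call a product of copies of $J$ and of the $\Sym^kC$, $k\le g-1$, \emph{basic}. Let $\cG$ be the class of varieties $T$ such that, for every basic $T'$, the product $T\times T'$ is in $\cR$ and its blocks are derived categories of basic varieties. Theorems~\ref{General}(b),(c) and~\ref{ElementaryTheorem} hold with $\cG$ in place of $\cR$, since $\bb$ is additive.

\begin{lemma}\label{Basic}
Basic varieties are in $\cG$. If $T\in\cG$, then $T\times\Sym^kC\in\cG$ for all $k$.
\end{lemma}

\begin{proof}
A basic variety has semiample canonical class. It is cut out by successive nef divisors in a product of copies of $J$ and $\Sym^{2g-1}C$, and restriction of cohomology is surjective by Macdonald's description. The ambient product is an iterated projective bundle over an abelian variety, so it is in $\cR$. By \cite{I1}, convergence of quantum cohomology passes to the ambient part of the cohomology of a smooth nef divisor. So Theorem~\ref{General}(a) applies.

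For $k\ge2g-1$, $\Sym^kC$ is a projective bundle over $J$. For $g\le k\le2g-2$ we use downward induction on $k$ and omit the factor $T$. Put $b=2g-1-k$ and fix distinct points $x_1,\dots,x_b$. For $m\le b$, the variety $\Sym^kC$ is cut out in $\Sym^{k+m}C$ by the equations $s_1,\dots,s_m$ of the loci of divisors through $x_1,\dots,x_m$. Let $H_m$ be the smooth hypersurface $\sum y_is_i=0$ in the corresponding split $\bP^{m-1}$-bundle over $\Sym^{k+m}C$.

A point of $H_b$ consists of a line bundle $M$ of degree $2g-1$, a section up to scale, and a point $y\in\bP(\bigoplus M_{x_i}^*)$ annihilating the section. Forgetting the section maps $H_b$ to a $\bP^{b-1}$-bundle $B$ over $J$. The fibers are hyperplanes in $\bP H^0(M)$, except where $y$ vanishes on $H^0(M)$. By Serre duality this locus is $\Sym^{b-1}C$, which is basic and has the expected codimension $g$. Its preimage is a projective bundle. Blowing up this preimage turns $H_b$ into a $\bP^{g-2}$-bundle over $\Bl_{\Sym^{b-1}C}B$. So $H_b\in\cG$.

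For $m\ge2$, blow up $H_m$ along $\{y_1=\dots=y_{m-1}=0\}\simeq\Sym^{k+m-1}C$, which is in $\cG$ by induction. The result is also the blow-up of a $\bP^{m-2}$-bundle over $\Sym^{k+m}C$ along the complete intersection
\[
\{s_m=0,\ y_1s_1+\dots+y_{m-1}s_{m-1}=0\}=H_{m-1}.
\]
By Theorem~\ref{ElementaryTheorem}, $H_m\in\cG$ implies $H_{m-1}\in\cG$. Finally, $H_1=\Sym^kC$.
\end{proof}

\begin{notation}
Fix $p\in C$. Parabolic bundles have a full flag at $p$, with weights in $(0,1)$ that are linearly independent over $\mathbb Q$ together with $1$. Let $U$ be the moduli space of stable parabolic bundles of rank $r$ and degree $d$. It is fine, projective, and smooth over $\Pic^dC$.

A parabolic bundle $F$ with a section $s\ne0$ is \emph{$\kappa$-stable} if two conditions hold. Every nonzero subbundle has parabolic slope less than $\kappa$. Every nonzero quotient bundle killing $s$ has parabolic slope greater than $\kappa$. Let $M_\kappa$ be the moduli space of such pairs. In rank $1$ it is a symmetric power of $C$ or empty.
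\end{notation}

We recall Thaddeus's wall-crossing for these spaces \cite[Section~8]{Th}. For $r\ge2$ and $\kappa$ outside a finite set of walls, $M_\kappa$ is projective. It is smooth over $\Pic^dC$, because an obstruction would be dual to a section $\varphi$ of $F^*\otimes K_C$ with $s\otimes\varphi$ scalar. It is empty for $\kappa\gg0$. For $d\gg0$ and $\kappa$ just above the slope of $F$, it is a projective bundle over $U$.

By the choice of weights, the strictly polystable objects on a wall have the form $(F',s)\oplus F''$, with both summands stable and of a fixed type. They form a product $M'\times U''$ of moduli spaces of smaller ranks. The stabilizer $\bC^*$ acts on normal directions with weights $\pm1$. So the two adjacent spaces have a common blow-up, with centers that are projective bundles over $M'\times U''$. If one center is empty, the other is a connected component. All this is smooth over $\Pic^dC$.

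\begin{proposition}\label{Parabolic}
Let $T\in\cG$, with a morphism $T\to\Pic^dC$. Then $T\times_{\Pic^dC}U\in\cG$. For $r\ge2$, the components of $T\times_{\Pic^dC}M_\kappa$ are in $\cG$.
\end{proposition}

\begin{proof}
We use induction on $r$, the case $r=1$ being trivial. After base change to $T$, the variety on a wall is
\[
(T\times M')\times_{\Pic^{d''}C}U'' .
\]
We have $T\times M'\in\cG$. This is Lemma~\ref{Basic} if $F'$ has rank $1$, and otherwise it is the induction hypothesis for the base $T\times\Pic^{d'}C$. So the variety on the wall is in $\cG$ by induction. Start from the empty chamber and cross the walls by Theorem~\ref{General}. This proves the second assertion. For the first, twist by a line bundle so that $d\gg0$, and descend along the projective bundle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Take $T=\{\Lambda\}$ and small weights. Since $r$ and $d$ are coprime, $T\times_{\Pic^dC}U$ is the full flag bundle of the Poincar\'e bundle restricted to $\{p\}\times N$. By Proposition~\ref{Parabolic} and Theorem~\ref{General}(b), $N\in\cG$. So $D^b(N)$ has a semiorthogonal decomposition into derived categories of basic varieties.

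It remains to count the blocks. The induction expresses $\bb(N)$ as a polynomial in the classes of $J$ and $\Sym^kC$, $0\le k\le g-1$, homogeneous of degree $r-1$. Cohomology obeys the same formulas for blow-ups and projective bundles, compatibly with monodromy. So the same polynomial computes $H^*(N)$. As a representation of $\mathrm{Sp}_{2g}$, $H^*(\Sym^kC)$ is $\bigwedge^kH^1(C)$ plus lower exterior powers, and $H^*(J)$ is $\bigwedge^gH^1(C)$ plus lower exterior powers. These classes, for $1\le k\le g-1$, freely generate the representation ring. So $H^*(N)$ determines the polynomial.
\end{proof}

\end{document}
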